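\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\title{End-to-end gluing of compact constant mean curvature surfaces in the optimal range of genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\del}{\partial}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\Proof}{\noindent{\bf Proof :} }
\newcommand{\Qed}{\hfill$\Box$\medskip}
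\newcommand{\Step}[1]{\medskip\noindent{\it #1}}

\begin{document}

\maketitle

\section{Introduction}

Compact constant mean curvature surfaces exist in Euclidean space in every genus, but little is known about the set they form. The only one of genus $0$ is the round sphere \cite{Hop}. The first tori were found by H. Wente \cite{Wen}, and tori have since been described by algebraic data \cite{Pin-Ste}, \cite{Hit}. N. Kapouleas produced surfaces of any genus $g\geq 3$ from spheres and Delaunay pieces with small necks \cite{Kap-2}. He reached genus $2$ by another method, the fusion of Wente tori \cite{Kap-3}.

\medskip

M. Jleli and F. Pacard \cite{Jle-Pac} gave a simpler construction for $g\geq3$, based on the end-to-end gluing of J. Ratzkin \cite{Rat}. Their surfaces have dihedral symmetry. Their theorem takes as a hypothesis two families of complete surfaces which are nondegenerate and have regular ends, and the examples offered for these families all have an end with small necks. Genus $2$ has been regarded as out of reach of Delaunay pieces (see the introduction of \cite{Bre-Kap}).

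\medskip

In this paper we show that Delaunay pieces do reach genus $2$, that they reach no lower genus, and that the construction needs no symmetry, no small necks and no hypothesis on the building blocks. We label the Delaunay surfaces $D_w$ by their weight $w$, which is $\tau|\tau|$ in the notation of \cite{Jle-Pac}. Unduloids have $0<w<1$ and nodoids have $w<0$. Theorems~\ref{th:1} and~\ref{th:2} give the following~:

\begin{quote}
\em If $w\in(-16/9,0)\cup(0,1)$, in particular for every unduloid, then $D_w$ is a limit of compact constant mean curvature surfaces of genus $g$ if and only if $g\geq 2$.
\end{quote}

For every $g\geq2$, the surfaces we obtain have uniformly bounded curvature and no symmetry at all. They are nondegenerate, in the sense that their only Jacobi fields come from rigid motions, and hence they are isolated. Isolation is announced in \cite{Jle-Pac} but is not part of the theorem proved there, and we know of no earlier example of positive genus for which nondegeneracy has been established. At least $c\,R^{3g-3}$ of our surfaces have area at most $R$.

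\medskip

We use three tools~:
\begin{itemize}
\item[(i)] The loop group method \cite{DPW}, and the surfaces with three Delaunay ends (trinoids) obtained with it in \cite{Sch}, \cite{SKKR}, \cite{Kil-Ros-Sch}, together with their B\"acklund transforms \cite{Kil-Sch-Ste}. We determine their bounded Jacobi fields. For trinoids with embedded ends, nondegeneracy was proved by a different method in \cite{Kor-Kus-Rat}, but a compact surface needs nodoid ends as well.
\item[(ii)] Balanced graphs, as in \cite{Kap-2}, and their stress forms, studied by R. Connelly \cite{Con}.
\item[(iii)] The spectral curve of a torus \cite{Hit}. See \cite{Car-Sch} for its use in describing limits of tori of fixed spectral genus.
\end{itemize}

The idea in genus $2$ is the following. When the weights of a trinoid add up to zero, its three ends point in the same direction along three distinct lines: a nodoid runs between two unduloids. Two such trinoids can be placed face to face. The underlying graph has three coincident edges, so it is not visible among embedded graphs.

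\medskip

The nodoids with $-3<w\leq-16/9$ are also obtained as limits, in every sufficiently large genus, and they are not limits of tori. We do not know the least genus for these. Nodoids with $w\leq-3$ are not treated.

\section{Delaunay surfaces}

Surfaces are connected and immersed, and constant mean curvature means mean curvature $1$, the value for the unit sphere. A congruence between two surfaces is a diffeomorphism induced by an isometry of $\R^3$, and a symmetry is a congruence of a surface with itself. The constants $c>0$ and $\gamma\in(0,1)$ may change from line to line.

\subsection{Isothermal parametrization}

In a conformal coordinate $z$, a constant mean curvature surface has metric $e^{2\omega}|dz|^2$ and holomorphic Hopf differential $Q\,dz^2$. The Gauss equation and the Jacobi operator are
\begin{equation}\label{eq:gauss}
4\omega_{z\bar z}+e^{2\omega}-|Q|^2e^{-2\omega}=0,\qquad
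\calL=e^{-2\omega}\left(4\del_z\del_{\bar z}+2e^{2\omega}+2|Q|^2e^{-2\omega}\right).
\end{equation}
Let $w\in\calW:=(-3,0)\cup(0,1)$ and $r_\pm:=\frac12(1\pm\sqrt{1-w})$. In the coordinate $\zeta=s+i\theta$, $\theta\in S^1$, take $Q=w/4$ and the solution $\omega(s)$ with $e^{\omega(0)}=r_+$, $\omega'(0)=0$. The Delaunay surface $D_w$ is parametrized by
\[
X_w(s,\theta)=\Big(e^\omega\cos\theta,\ e^\omega\sin\theta,\ \int_0^s(e^{2\omega}+w/4)\,ds\Big).
\]
The function $\omega$ has a period $s_w$, to which corresponds a translation of $D_w$ of length $T(w)$. By \cite[proof of Lemma 1]{Jle-Pac}, according as $w>0$ or $w<0$,
\[
T(w)=\int_{-\pi/2}^{\pi/2}\sqrt{\sin^2x+w\cos^2x}\,dx\qquad\mbox{or}\qquad
T(w)=\int_{-\pi/2}^{\pi/2}\frac{\sin^2x\,dx}{\sqrt{\sin^2x-w}}.
\]
Hence $T$ is real analytic on $\calW$, and
\begin{equation}\label{eq:T}
T>0,\qquad T'>0,\qquad T>wT',\qquad \lim_{w\to0}wT'/T=0 .
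\end{equation}

We write $D(\vec f,\vec b)$, with $\vec f=w\vec a$, for the image of $D_w$ by a rigid motion sending $\vec e_3$ to the unit vector $\vec a$ and the origin to $\vec b$. The sign of $w$ is understood. On any constant mean curvature surface, the flux of a Killing field $Y$ through a cycle depends only on the homology class of the cycle \cite{Kor-Kus-Sol}. Through a parallel of $D(\vec f,\vec b)$ it equals $\frac\pi2\,\vec f\cdot Y(\vec b)$.

\begin{definition}
Surfaces $S_n$ converge to $D_w$ if there are $R_n\to\infty$ and embeddings of $[-R_n,R_n]\times S^1$ in $S_n$ whose compositions with the immersions of $S_n$ converge to $X_w$, smoothly on compact sets.
\end{definition}

\subsection{The Jacobi operator}

Varying $(\vec f,\vec b)$ gives the geometric Jacobi fields $\phi[\dot f,\dot b]$, and $\phi[0,\dot b]=\dot b\cdot\vec N$, where $\vec N$ is the unit normal. The point $\vec b$ may be replaced by $\vec b+nT\vec a$. Therefore
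\begin{equation}\label{eq:shift}
\phi[\dot f,\dot b](s+ns_w,\theta)=\phi[\dot f,\dot b+n\,{\mathcal C}\dot f](s,\theta),\qquad
{\mathcal C}:=T'\,\vec a\otimes\vec a+\frac Tw\,(I-\vec a\otimes\vec a).
\end{equation}
As ${\mathcal C}$ is invertible, these fields form a $6$-dimensional space, in which the bounded fields are those with $\dot f=0$. They are all the Jacobi fields with Fourier modes $0,\pm1$ in $\theta$. Differentiating the flux, we get for $\phi=\phi[\dot f,\dot b]$
\begin{equation}\label{eq:green}
\int_{S^1}\big((Y\cdot\vec N)\,\del_s\phi-\phi\,\del_s(Y\cdot\vec N)\big)\,d\theta=\frac\pi2\big(\dot f\cdot Y(\vec b)+\vec f\cdot dY(\dot b)\big).
\end{equation}

\begin{lemma}\label{le:tube}
Let $w$ lie in a compact subset of $\calW$ and let $\gamma$ be small. Assume that on $[0,L]\times S^1$ we have $|u|\leq1$ and $|\calL_{D_w}u|\leq\delta+c_0e^{-2\gamma d}$, where $L\geq1$ and $d=\min(s,L-s)$. Let $\phi$ be the geometric Jacobi field whose Cauchy data at $s=L/2$ agree with those of $u$ in the modes $0,\pm1$. Then
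\[
\|(u-\phi)(s,\cdot)\|_{L^2(S^1)}\leq c\,(L^2\delta+e^{-\gamma d}).
\]
If $L=\infty$ and $\delta=0$, the bound $c\,e^{-\gamma s}$ holds with $\phi=\vec e\cdot\vec N$ for some vector $\vec e$.
\end{lemma}
\Proof By (\ref{eq:shift}), the propagator from $s'$ to $s$ of the modes $0,\pm1$ is bounded by $c(1+|s-s'|)$. For these modes the result follows by variation of constants, starting from $L/2$, or from infinity if $L=\infty$.

Let $y(s)$ be the $L^2$ norm of the other modes and let $V=2e^{2\omega}+2Q^2e^{-2\omega}$. In the weak sense, $y''+(V-4)y\geq-c(\delta+e^{-2\gamma d})$. The positive periodic function $\psi=e^\omega+|Q|e^{-\omega}$ satisfies $\psi''+V\psi=\max(1,1-w)\psi$, and $\max(1,1-w)<4$. So $\psi$ and $\psi e^{\pm\gamma s}$ are strict supersolutions, and the maximum principle gives $y\leq c(\delta+e^{-\gamma d})$. \Qed

\section{Building blocks}

\subsection{Extended frames}

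Given $(\omega,Q)$ and $\lambda\in\C^*$, set
\begin{equation}\label{eq:alpha}
\alpha=\frac12\mat{\omega_z}{\lambda^{-1}e^\omega}{Qe^{-\omega}}{-\omega_z}dz-\frac12\mat{\omega_{\bar z}}{\bar Qe^{-\omega}}{\lambda e^\omega}{-\omega_{\bar z}}d\bar z .
\end{equation}
The Gauss and Codazzi equations say that $d+\alpha$ is flat. Let $F^{-1}dF=\alpha$, with $F$ unitary for $\lambda=e^{i\epsilon}$, and identify $\mathfrak{su}_2$ with $\R^3$ so that the bracket is the cross product. The immersion is the traceless part of $\del_\epsilon F\,F^{-1}$ at $\epsilon=0$, and $\vec N=F\diag(i/2,-i/2)F^{-1}$. The immersion closes along a loop if and only if the monodromy of $F$ is $\pm I+O(\epsilon^2)$.

A smooth loop $B:S^1\to GL_2(\C)$ is {\em positive} if it extends to a holomorphic map from the unit disc to $GL_2(\C)$, with $B(0)$ upper triangular with positive diagonal. By the Iwasawa decomposition \cite[Theorem 8.1.1]{Pre-Seg}, every smooth loop is uniquely a product $FB$ of a unitary and a positive loop. The factors depend smoothly on the loop, in each Sobolev norm.

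Assume that
\[
\Phi^{-1}d\Phi=\eta=\mat0{\lambda^{-1}\eta_+}{\eta_-}0dz,
\]
where $\eta_\pm$ are holomorphic in $(z,\lambda)$ and $\eta_+|_{\lambda=0}$ is a positive constant. If $\Phi=FB$, then
\begin{equation}\label{eq:gauge}
F^{-1}dF=B\eta B^{-1}-dB\,B^{-1}.
\end{equation}
This form is skew-hermitian on $S^1$, and its only pole in the disc is at $0$. It follows that it is of the form (\ref{eq:alpha}), with $e^\omega=2\eta_+B_{11}/B_{22}$ and $Q=4\eta_+\eta_-$ evaluated at $\lambda=0$. This is the method of \cite{DPW}.

We set
\[
t:=-\frac{(\lambda-1)^2}{4\lambda},\qquad k:=\sqrt{1-wt},\qquad A:=\frac12\mat0{r_+\lambda^{-1}+r_-}{r_+\lambda+r_-}0 .
\]
On $S^1$ we have $t\in[0,1]$, and $A$ is hermitian with eigenvalues $\pm k/2$, where $0<k<2$. Write $e^{\zeta A}=F_0B_0$. Since $e^{i\theta A}$ is unitary, $B_0$ depends only on $s$, and the initial conditions at $s=0$ show that $F_0$ is a frame of $D_w$. The derivatives of $F_0$ on $S^1$ grow polynomially in $s$. Hence, on $S^1$ and for $s\geq0$,
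\begin{equation}\label{eq:B0}
B_0^{\pm1}=O(e^{(1-\gamma)s}),\quad\mbox{together with all derivatives in $s$ and $\lambda$.}
\end{equation}

\subsection{Admissible weights}

For $w_1,w_2,w_3\in\calW$, set $k_j=\sqrt{1-w_jt}$ and $\ell_j=\pi|1-k_j|$.

\begin{definition}
The triple $(w_1,w_2,w_3)$ is admissible if, for all $t\in(0,1]$, the $\ell_j$ satisfy the strict triangle inequalities and $\ell_1+\ell_2+\ell_3<2\pi$, and if one of the following holds~:
\begin{itemize}
\item[(a)] the $|w_j|$ satisfy the strict triangle inequalities (transverse case, $\iota:=0$);
\item[(b)] $w_1,w_2>0$ and $w_1+w_2+w_3=0$ (parallel case, $\iota:=1$).
\end{itemize}
\end{definition}

Observe that $\ell_j/t\to\pi|w_j|/2$ as $t\to0$. In the parallel case, $\ell_1+\ell_2-\ell_3=\pi\sum(1-k_j)$ is positive on $(0,1]$ and vanishes to order exactly $2$ at $t=0$. So transverse triples form an open set of $\R^3$, and parallel triples an open set of a plane. Both sets are stable under multiplication by a number in $(0,1]$.

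\begin{lemma}\label{le:adm}
Assume that $1>w_1\geq w_2>0>w_3\geq-w_1-w_2$ and that $|1+k_2-k_3|<k_1$ at $t=1$. Then the triple is admissible.
\end{lemma}
\Proof We have $\ell_3<\pi|w_3|t/2\leq\ell_1+\ell_2$ and $\ell_2\leq\ell_1$. The two remaining inequalities read
\[
k_3<1+k_1+k_2\qquad\mbox{and}\qquad\frac{w_1-w_2}{k_1+k_2}<\frac{|w_3|}{1+k_3}.
\]
They hold at $t=1$ by assumption, hence on $[0,1]$ by monotonicity. At $t=0$ the second gives $w_1<w_2+|w_3|$. \Qed

\subsection{Plain and twisted trinoids}

The surfaces below come from the papers quoted in (i) of the Introduction. We include a proof because we need the borderline parallel case, and because \S3.4 uses the details.

\begin{proposition}\label{pr:tri}
To each admissible triple corresponds a conformal constant mean curvature immersion of $\Sigma=\C\setminus\{0,1\}$, the plain trinoid. If the weights are not all of the same sign there is a second one, the twisted trinoid. They have the following properties~:
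\begin{itemize}
\item[(i)] The $j$-th end is a normal graph over the half $s\geq0$ of some $D(w_j\vec a_j,\vec b_j)$, for a function which is $O(e^{-\gamma s})$ with all its derivatives.
\item[(ii)] The two trinoids have the same oriented axes. In the transverse case the axes are pairwise non parallel and concurrent. In the parallel case $\vec a_1=\vec a_2=\vec a_3=:\vec a$, and the projections $x_j$ of the axes on $\vec a^\perp$ satisfy $\sum w_jx_j=0$ and $\sum w_j|x_j|^2>0$.
\item[(iii)] Locally among triples of the same type, the trinoids and the $\vec a_j,\vec b_j$ depend continuously on the weights, and the estimate in (i) is uniform.
\item[(iv)] The twisted trinoid is not congruent to any plain one. If its weights are distinct, it has no symmetry other than the identity.
\end{itemize}
\end{proposition}

\Proof We take $\eta_+=1$ and $\eta_-=-\lambda tq$, where
\[
q=\frac{w_1(1-z)+w_2z+w_3z(z-1)}{4z^2(z-1)^2}.
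\]
The rows of $\Phi$ are then $(\lambda y',y)$, where $y''+tqy=0$, and the Hopf differential is $q\,dz^2$. Under a change of coordinate $z=z(\zeta)$, $y$ is multiplied by $(z')^{-1/2}$. Accordingly $\Phi$ is multiplied on the right by a lower triangular matrix, polynomial in $\lambda$ and diagonal at $\lambda=0$, and $F$ by a diagonal unitary matrix independent of $\lambda$. We use such changes without further comment.

\Step{Step 1: the punctures.} At the $j$-th puncture, choose a M\"obius coordinate $x$ in which the Hopf differential is $(w_j/4x^2+O(1))\,dx^2$, and put $x=e^{-\zeta}$. The equation becomes $y_{\zeta\zeta}=(k_j^2/4+t\,O(x^2))\,y$. Let $A$ be the matrix associated with $w_j$, and let $\Gamma=\diag(1,(r_++r_-\lambda)/2)$, which is a positive loop. The method of Frobenius gives
\begin{equation}\label{eq:frob}
\Phi\,\Gamma=C_j(\lambda)\,e^{\zeta A}P(x,\lambda),\qquad P=I+t\,O(x^2),
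\end{equation}
wherever $k_j\notin\{\pm2,\pm3,\ldots\}$. This covers $\lambda$ near $S^1$, and all non real $t$. We set $K_j:=iC_jAC_j^{-1}$. The monodromy about the puncture is $M_j=-\exp(2\pi K_j)$.

\Step{Step 2: unitarization.} Start with the basis of Frobenius solutions $y$ at the first puncture, which is analytic in $t$ near $[0,1]$. The matrices $M_j$ are then analytic in $t$ and equal to $I$ at $t=0$. Their product is $I$, their traces are $2\cos\ell_j$, and $M_1$ is diagonal. Let $m_{ab}$ be the entries of $M_2$. The traces of $M_2$ and $M_1M_2$ give $m_{22}=\bar m_{11}$ for $t\in[0,1]$, and
\begin{equation}\label{eq:Delta}
\begin{aligned}
-m_{12}m_{21}\sin^2\pi k_1&=-4\prod_{\pm,\pm}\cos\frac\pi2(k_1\pm k_2\pm k_3)\\
&=4\sin\frac{\ell_1+\ell_2+\ell_3}2\prod_{\rm cyclic}\sin\frac{\ell_1+\ell_2-\ell_3}2 .
\end{aligned}
\end{equation}
So $m_{12}m_{21}$ is negative on $(0,1]$ and vanishes to order $2+\iota$ at $t=0$. Exchanging the two solutions if necessary, we may assume that $m_{12}$ vanishes to order $1$ and $m_{21}$ to order $1+\iota$. Multiply $\Phi$ on the left by
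\[
\diag\Big((1-\lambda)^\iota\,\big|(4t)^{-\iota}m_{21}/m_{12}\big|^{1/2},\ 1\Big).
\]
Since $|1-\lambda|^2=4t$, the monodromy becomes unitary on $S^1$. It is irreducible for $\lambda\neq1$, and it is $I+O(\epsilon^2)$. The loop $\Phi$ is invertible on $S^1$, except in the parallel case, where $\det\Phi$ has a simple zero at $\lambda=1$.

Now $K_1$ is diagonal and the off-diagonal entries of $M_2$ vanish to order $2+\iota$ in $\epsilon$, whereas $\sin\pi k_2$ vanishes to order $2$. Hence
\begin{equation}\label{eq:bracket}
[K_1,K_2]\ \mbox{ vanishes to order exactly $\iota$ at $\epsilon=0$.}
\end{equation}

\Step{Step 3: the twist.} Assume that the weights have different signs, and put $t=-v^2$. For $v$ large and suitable branches, $k_1+k_2+k_3=c_1v+O(1/v)$, where $c_1=\sum\sqrt{w_j}$ lies in the open first quadrant. This function takes every large odd integer value at a simple point, and the corresponding $t$ is not real. Fix one such $t_0$, and let $\lambda_0$ be the point above it in the unit disc; it is not real. No $k_j(t_0)$ is an integer, so only one of the four cosines in (\ref{eq:Delta}) vanishes, and their product has a simple zero at $t_0$. The first equality of (\ref{eq:Delta}) holds near $t_0$ in any basis diagonalizing $M_1$. Thus $d+\eta(\lambda_0)$ has exactly one parallel line field $\mathbb L$ on $\Sigma$.

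\Step{Step 4: factorization.} Let $Z$ be the set which contains $1$ in the parallel case, $\lambda_0$ in the twisted case, and nothing else. We factor $\Phi=FB$, with $F$ unitary and $B$ positive except that $\det B$ has simple zeros on $Z$. In the twisted case we require $\ker B(\lambda_0)=\mathbb L$.

To do so, take a product $G$ of factors $I-(\lambda/\lambda_*)\Pi_*$, one for each $\lambda_*\in Z$. Here $\Pi_*$ is an orthogonal projection of rank one, chosen so that $\ker G(1)=\ker\Phi(1)$ and, in the twisted case, $\ker G(\lambda_0)=\mathbb L$. The Iwasawa decomposition $\Phi G^{-1}=FB'$ gives $B=B'G$. The factorization is unique, because the quotient of two factors $B$ is both unitary and positive. Hence $B$ is single valued on $\Sigma$, and $F$ has the monodromy of $\Phi$.

Since $\mathbb L$ is parallel, $B\eta-dB$ annihilates $\mathbb L$ at $\lambda_0$. So (\ref{eq:gauge}) has no pole there. It is smooth on $S^1$, being equal to $F^{-1}dF$. It is therefore of the form (\ref{eq:alpha}), and $F$ defines an immersion of $\Sigma$.

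\Step{Step 5: the ends.} On $S^1$, both $e^{2\pi iA}$ and $C_je^{2\pi iA}C_j^{-1}$ are unitary, so $C_j^*C_j$ commutes with $A$. The eigenvalues $m$ of $\lambda A$ define the Riemann surface
\[
{\mathcal Y}=\{(\lambda,m)\ :\ |\lambda|\leq1,\quad 4m^2=\lambda(r_++r_-\lambda)(r_+\lambda+r_-)\},
\]
which is an annulus. The eigenvalues of $C_j^*C_j$ define a real analytic function $\sigma^2\geq0$ on $\del{\mathcal Y}$. Its only zero is a double zero, above $\lambda=1$, in the parallel case. In the twisted case, $\mathbb L$ is the image by $\Gamma P^{-1}$ of an eigenline of $A(\lambda_0)$, which singles out a point of ${\mathcal Y}$.

We claim that there are $s_0\in\R$ and a holomorphic function $e$ on ${\mathcal Y}$, with simple zeros at these points and no other zeros, such that
\[
|e|\,e^{s_0m/\lambda}=\sigma\qquad\mbox{on }\del{\mathcal Y}.
\]
Indeed, take any $e_*$ with these zeros, and solve the Dirichlet problem with data $\log(\sigma/|e_*|)-s_0m/\lambda$. As $m/\lambda$ is positive on one boundary circle and negative on the other, we can choose $s_0$ so that the solution has no flux. It is then the real part of a holomorphic function, whose exponential is $e/e_*$.

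Write $e=e_0(\lambda)+e_1(\lambda)m$, normalized so that $e_0(0)>0$, and put $E=e_0I+e_1\lambda A$. This matrix commutes with $A$. The loop $U_j=C_jE^{-1}e^{-s_0A}$ is unitary on $S^1\setminus\{1\}$ and meromorphic near $1$, hence smooth. Let $P_0=I$ in the plain case, and in the twisted case
\[
P_0=I+\frac{\lambda(\lambda-1)}{\lambda_0(\lambda_0-1)}\big(P(x,\lambda_0)-I\big).
\]
Evaluating $F_0$ and $B_0$ at $\zeta+s_0$, we have
\[
\Phi=U_jF_0\,W\,B_0EP_0\Gamma^{-1},\qquad W:=B_0E\,PP_0^{-1}E^{-1}B_0^{-1}.
\]
Now $PP_0^{-1}-I=(\lambda-1)\,O(e^{-2s})$, and $(\lambda-1)E^{-1}$ is smooth on $S^1$. By (\ref{eq:B0}), $W-I=O(e^{-\gamma s})$ with all derivatives. The same is then true of the Iwasawa factors of $W=F_1B_1$. By uniqueness in Step 4,
\begin{equation}\label{eq:FB}
F=U_jF_0F_1,\qquad B=B_1B_0EP_0\Gamma^{-1}.
\end{equation}
This proves (i). Each step is continuous in the weights, with locally uniform estimates, and this proves (iii).

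\Step{Step 6: the axes.} We have $K_j=iU_jAU_j^{-1}$. Hence the rotations of the $j$-th asymptotic Delaunay surface are generated by the Killing field $X\mapsto\del_\epsilon K_j+[K_j,X]$, taken at $\epsilon=0$. Also $\vec a_j=\pm K_j|_{\epsilon=0}$, with a sign depending only on $w_j$. These data depend only on $\Phi$, so they are the same for both trinoids.

By (\ref{eq:bracket}), the first two axes are not parallel if $\iota=0$, and are parallel and distinct if $\iota=1$. Conservation of flux gives $\sum w_j\vec a_j=0$ and $\sum w_j\vec b_j\times\vec a_j=0$. Three non parallel forces in equilibrium are concurrent. In the parallel case these equations give $\vec a_1=\vec a_2=\vec a_3$ and $\sum w_jx_j=0$, whence
\[
\sum w_j|x_j|^2=\frac{w_1w_2}{w_1+w_2}\,|x_1-x_2|^2>0 .
\]

\Step{Step 7: symmetries.} Consider the twisted trinoid. Near $\lambda_0$, the monodromy of $\alpha$ is holomorphic and has the same traces as that of $\eta$, so it satisfies (\ref{eq:Delta}). Its entries $m_{12}$ and $m_{21}$ therefore do not both vanish at $\lambda_0$. Hence
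\begin{equation}\label{eq:simple}
d+\alpha(\lambda_0)\ \mbox{ has no nonzero traceless parallel endomorphism.}
\end{equation}
But $B(\lambda_0)$ is a parallel homomorphism of rank one from $d+\eta(\lambda_0)$ to $d+\alpha(\lambda_0)$. So these two connections are not gauge equivalent. They are equivalent at every other point of the punctured disc, and at every point for a plain trinoid.

A congruence between trinoids is a M\"obius or anti-M\"obius map which preserves the Hopf differentials. It preserves the gauge classes of $\alpha$ and $\eta$, up to complex conjugation and $\lambda\mapsto\bar\lambda$ in the second case. So the twisted trinoid is not congruent to a plain one. Since $\lambda_0\neq\bar\lambda_0$, its symmetries are M\"obius maps. If the weights are distinct, such a map fixes the three punctures and is the identity. \Qed

\subsection{Jacobi fields}

\begin{proposition}\label{pr:jac}
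Every bounded Jacobi field on a plain or twisted trinoid is of the form $Y\cdot\vec N$. In the transverse case $Y$ is a translation. In the parallel case it is the sum of a translation and a multiple of $X\mapsto\vec a\times X$.
\end{proposition}

\Proof These fields span a space of dimension $3+\iota$, so it is enough to bound the dimension by $3+\iota$. Let $u$ be a bounded Jacobi field. By Lemma~\ref{le:tube} and elliptic estimates, there are vectors $\vec u_j$ such that $u-\vec u_j\cdot\vec N$ decays exponentially on the $j$-th end, with its derivatives.

By (\ref{eq:gauss}), $u$ also solves the linearized Gauss equation. Let $\beta=\beta[u]$ be the derivative of $\alpha$ when $\omega$ moves in the direction $u$ and $Q$ is fixed. It is closed for $d_\alpha=d+[\alpha,\cdot\,]$. For a translation field it is exact. Indeed, if $\sigma=F^{-1}\vec e\,F|_{\lambda=1}$, then $\vec e\cdot\vec N=-2i\sigma_{11}$, and a direct computation gives
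\begin{equation}\label{eq:transl}
\beta[\vec e\cdot\vec N]=d_\alpha\xi^{\vec e},\qquad
\xi^{\vec e}=\frac i{1-\lambda}\mat{(1+\lambda)\sigma_{11}}{2\sigma_{12}}{2\lambda\sigma_{21}}{-(1+\lambda)\sigma_{11}}.
\end{equation}

Call a function of $\lambda\in S^1\setminus\{1\}$ {\em tame} if, after multiplication by a power of $\lambda(\lambda-1)(\lambda-\lambda_0)$, it is smooth on $S^1$ and extends holomorphically to the disc. The last factor is omitted in the plain case.

\Step{Step 1: $\beta$ has a tame primitive.} Let $\hat B=B\diag(\lambda^{-1},1)$ and $\hat\beta=\hat B^{-1}\beta\hat B$. This form is tame, and it is closed for the connection with form $\hat\eta=\left(\begin{smallmatrix}0&1\\R&0\end{smallmatrix}\right)dz$, where $R=-tq$. By (\ref{eq:B0}) and (\ref{eq:FB}), in the coordinate $\zeta$ on each end, $(1-\lambda)\hat\beta=O(e^{(2-\gamma)s})$ with all derivatives. For $\chi=\left(\begin{smallmatrix}h&V\\m&-h\end{smallmatrix}\right)$ we have
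\[
(d_{\hat\eta}\chi)^{1,0}=\mat{h_z+m-RV}{V_z-2h}{m_z+2Rh}{-h_z-m+RV}dz,\qquad (d_{\hat\eta}\chi)^{0,1}=\chi_{\bar z}\,d\bar z .
\]
Under changes of coordinate, $V$ is a vector field and $\hat\beta^{0,1}_{12}$ is a Beltrami differential. The latter is $O(|x|^{\gamma-2})$ at the punctures, hence integrable on the Riemann sphere. The Cauchy transform gives a tame solution of $\bar\del V=\hat\beta_{12}^{0,1}$ with $V=O(|x|^{\gamma-1})\,\del_x=O(e^{(2-\gamma)s})\,\del_\zeta$. Elliptic estimates give the same bound for its derivatives.

Next choose $h$, and then $m$, so that the $(1,0)$ part of $\hat\beta-d_{\hat\eta}\chi$ is $\left(\begin{smallmatrix}0&0\\r&0\end{smallmatrix}\right)dz$. Since this form is closed and the upper right entry of its $(0,1)$ part vanishes, its whole $(0,1)$ part vanishes and $r$ is holomorphic. The bounds show that the quadratic differential $r\,dz^2$ has poles of order at most $3$.

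Adding to $V$ a holomorphic vector field $V_0$ of the sphere changes $r$ by $t\,(q'V_0+2qV_0')$. The values of $V_0$ at the three punctures are arbitrary, so a tame choice of $V_0$ removes the triple poles. Let $r_j$ be the coefficient of the remaining double pole at the $j$-th puncture.

Integrate the closed form $\tr(K_jF\beta F^{-1})$ over a parallel of the $j$-th end. The result is unchanged if an exact form is added to $\beta$. By (\ref{eq:frob}), it is a nonzero multiple of $r_j$. By (\ref{eq:transl}), we may also replace $\beta$ by $\beta[u-\vec u_j\cdot\vec N]$, and letting $s\to\infty$ shows that the integral is $0$. So $r\,dz^2$ has at most three simple poles, and $r=0$. Thus $\xi=\hat B\chi\hat B^{-1}$ is tame and traceless, and $d_\alpha\xi=\beta$.

For $\lambda\in S^1\setminus\{1\}$ the monodromy is irreducible, so $\xi$ is unique and skew-hermitian. By reflection, $\xi$ is a rational function of $\lambda$.

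\Step{Step 2: the only possible pole of $\xi$ is $\lambda=1$.} By reflection it is enough to consider $\lambda_0$ and $0$. At $\lambda_0$, the leading coefficient of a pole would be parallel, which (\ref{eq:simple}) excludes.

At $0$, put $\lambda=\kappa^2$, and multiply all $(1,2)$ entries by $\kappa$ and all $(2,1)$ entries by $\kappa^{-1}$. This is a conjugation, after which
\begin{equation}\label{eq:kappa}
\alpha=\kappa^{-1}\varphi\,dz+\alpha_0-\kappa\,\varphi^*d\bar z,\qquad\varphi=\frac12\mat0{e^\omega}{Qe^{-\omega}}0 .
\end{equation}
Moreover $\beta=\kappa^{-1}\beta_{-1}+O(1)$, with $\tr(\varphi\beta_{-1})=0$. Suppose that $\xi$ has a pole of order $N\geq1$ in $\kappa$. At order $\kappa^{-N-1}$, the equation $d_\alpha\xi=\beta$ shows that the leading coefficient is $\varrho\varphi$ for some function $\varrho$. At order $\kappa^{-N}$, taking the trace against $\varphi$ gives $2Q\,d\varrho+\varrho\,dQ=0$. So $\varrho^2Q$ is constant. As $Q=q$ has a zero in $\Sigma$, we get $\varrho=0$, a contradiction.

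We return to the original gauge. The coefficient of $\lambda^{-1}$ in $d_\alpha\xi=\beta$ gives $u=-2\,\xi_{11}|_{\lambda=0}$. If $\xi$ has no pole at $1$, it is independent of $\lambda$ and skew-hermitian. Then $u$ is both real and imaginary, so $u=0$.

\Step{Step 3: the pole at $\lambda=1$.} Since $d(F\xi F^{-1})=F\beta F^{-1}$ is smooth in $\epsilon$, the polar part of $F\xi F^{-1}$ at $\epsilon=0$ does not depend on $z$. It depends linearly on $u$, and by Step 2 it determines $u$.

On the $j$-th end, the differential of $F(\xi-\xi^{\vec u_j})F^{-1}$ decays exponentially, uniformly for $\lambda\in S^1$. So this function has a limit at infinity. The limit commutes with $M_j$, hence equals $c_j(\epsilon)K_j$ with $c_j$ real. At a fixed point $z$ we obtain
\[
F\xi F^{-1}=c_1K_1+O(1/\epsilon)=c_2K_2+O(1/\epsilon).
\]
Taking the bracket with $K_2$ and using (\ref{eq:bracket}), we find $c_1=O(\epsilon^{-1-\iota})$. The polar part is therefore $\epsilon^{-1}\vec e$ if $\iota=0$, and $c'\epsilon^{-2}\vec a+\epsilon^{-1}\vec e$ with $c'\in\R$ if $\iota=1$. It lies in a space of dimension $3+\iota$. \Qed

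\section{The construction}

\subsection{Frameworks}

Consider a connected trivalent graph without loops, with $2g-2$ vertices and $3g-3$ edges. Multiple edges are allowed. Give each vertex $v$ a position $p_v\in\R^3$ and each edge $e$ a weight $w_e\in\calW$. For an edge $e=vv'$, write $p_{v'}-p_v=l_e\,\vec a_{ve}$ with $l_e>0$ and $|\vec a_{ve}|=1$.

\begin{definition}
These data form a framework of genus $g$ if $\sum_{e\ni v}w_e\vec a_{ve}=0$ at every vertex and, either all vertices carry transverse admissible triples, or $g=2$ and the two vertices carry a parallel admissible triple. The framework is nondegenerate if the kernel of the quadratic form
\[
\calH(\dot p)=\sum_{e=vv'}\frac1{l_e}\left(\frac{T(w_e)}{T'(w_e)}\big((\dot p_{v'}-\dot p_v)\cdot\vec a_{ve}\big)^2+w_e\big|(\dot p_{v'}-\dot p_v)\times\vec a_{ve}\big|^2\right)
\]
consists of the restrictions of Killing fields.
\end{definition}

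\begin{lemma}\label{le:frame}
Let $w\in\calW$. Let $g\geq2$ if $w>-16/9$, and let $g$ be large enough otherwise. There is a framework of genus $g$ with an edge of weight $w$, and with a vertex whose three weights are distinct and not of the same sign. It is nondegenerate if $w>-16/9$. Otherwise it becomes nondegenerate when all weights are multiplied by $\rho$, for all $\rho<1$ close enough to $1$.
\end{lemma}

\Proof We use two consequences of Lemma~\ref{le:adm}.
\begin{itemize}
\item[(1)] Let $w_1\in(0,1)$, and define $w_3$ either by $w_3=-w_1-w_2$ or by $w_3=-(w_1^2+w_2^2)^{1/2}$. Then the triple is admissible for some $w_2\in(0,w_1)$. Indeed, at $t=1$, the quantity $1+k_2-k_3$ is positive for $w_2=0$ and less than $k_1$ for $w_2=w_1$.
\item[(2)] The triple $(w_1,w_1,w_3)$ is admissible if $0<-w_3\leq2w_1<16/9$. It is also admissible for any $w_1\in(0,1)$ if $w_3<0$ is close enough to $0$.
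\end{itemize}

For $g=2$, join two points by three edges carrying a parallel triple, given by (1) or by a small perturbation of (2). As $\sum w_e=0$, the form $\calH$ is a positive multiple of $((\dot p_{v'}-\dot p_v)\cdot\vec a)^2$. So the framework is nondegenerate.

For $g=m+1\geq3$, take a strictly convex plane polygon with vertices $f_i$, $i\in{\mathbb Z}/2m$, in counterclockwise order and with $f_{i+m}=-f_i$. Put
\[
p_i=\frac{f_{i-1}-f_i}{\det(f_{i-1},f_i)} .
\]
Then $\det(p_i,f_{i-1})=\det(p_i,f_i)=1$, and by convexity $p_{i+1}-p_i$ is a positive multiple of $f_i$. Give the side $p_ip_{i+1}$ the weight $|f_i|$, and the diagonal $p_ip_{i+m}$ the weight $-|f_i-f_{i-1}|$. Every vertex is balanced. We choose the polygon as follows.
\begin{itemize}
\item If $w>0$, take $w_1=w$ and $w_2$ as in the second case of (1). Let $f_0=w_1\vec e_1$, and put $f_1,\ldots,f_{m-1}$ on the circle of radius $w_2$, close to $w_2\vec e_2$.
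\item If $-16/9<w<0$, put all the $f_i$ on a circle of radius between $|w|/2$ and $8/9$, with $|f_1-f_0|=|w|$. Then move $f_0$ slightly, keeping this distance.
\item If $w\leq-16/9$, take the regular polygon of radius $|w|$ and change the sign of all weights. The triples are $(w,w,2|w|\sin(\pi/2m))$, which are admissible for large $m$. Then change $|f_1|$ slightly.
\end{itemize}
In each case all triples are transverse and admissible, and the weights at $p_1$ are distinct.

We claim that, before any change of sign, the stress form $\Omega(x)=\sum_e(w_e/l_e)(x_{v'}-x_v)^2$ is nonnegative, and that its kernel consists of the affine functions of $p_v$. This is a special case of a theorem in \cite{Con}, and here is a direct proof. Affine functions are in the kernel by balancing. Functions which are even and odd under $i\mapsto i+m$ are orthogonal. On even functions only the sides contribute, so the claim is clear. If $x$ is odd, subtract a linear function to get $x_0=x_m=0$. The linear function $y_i=\det(p_0,p_i)$ is positive for $0<i<m$, and summation by parts gives
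\[
\Omega(x)=2\sum_{i=1}^{m-2}\frac{|f_i|}{|p_{i+1}-p_i|}\,y_iy_{i+1}\Big(\frac{x_{i+1}}{y_{i+1}}-\frac{x_i}{y_i}\Big)^2 .
\]
This proves the claim.

Applying $\Omega$ to each component of $\dot p$, we have in the first two cases
\[
\calH(\dot p)=\Omega(\dot p)+\sum_e\frac1{l_e}\Big(\frac{T(w_e)}{T'(w_e)}-w_e\Big)\big((\dot p_{v'}-\dot p_v)\cdot\vec a_{ve}\big)^2 .
\]
Both terms are nonnegative by (\ref{eq:T}). If both vanish, $\dot p$ is an affine field which stretches no edge. There are three distinct edge directions in the plane, so $\dot p$ is a Killing field.

In the third case, multiply the weights by $\rho\in(0,1]$. By (\ref{eq:T}),
\[
\rho^{-1}\calH=-\Omega+\sum_ec_e(\rho)\big((\dot p_{v'}-\dot p_v)\cdot\vec a_{ve}\big)^2,\qquad\lim_{\rho\to0}c_e(\rho)=+\infty .
\]
Suppose that, along a sequence $\rho\to0$, there are unit vectors $\dot p_\rho$ in the kernel which are orthogonal to the Killing fields. A limit $\dot p$ stretches no edge. Pairing $\dot p_\rho$ with $\dot p$ then gives $\Omega(\dot p)=0$ in the limit, so $\dot p$ is a Killing field, a contradiction. Hence the framework is nondegenerate for small $\rho$. By analyticity, the degenerate values of $\rho$ are isolated in $(0,1]$. \Qed

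\subsection{Connection of the ends}

Fix a nondegenerate framework, and choose a plain or a twisted trinoid at each vertex. Let $\nu_e^0=l_e/T(w_e)$. For $(\nu,\delta)$ close to $(\nu^0,0)$, define the weight of each edge as a function of its length by
\begin{equation}\label{eq:len}
l_e=\nu_eT(w_e)+\delta_e .
\end{equation}
The balancing condition says that $p$ is a critical point of $\sum_e\int^{l_e}w_e\,dl$. This function is invariant under rigid motions, and its Hessian at the initial data is $\calH$. We apply the implicit function theorem on a slice transverse to the rigid motions. It gives nondegenerate frameworks which satisfy (\ref{eq:len}) and depend smoothly on $(\nu,\delta)$.

Given such a framework and a large integer $n$, we place the trinoids.
\begin{itemize}
\item In the transverse case, the weights determine the angles between the axes. So we can place the trinoid of $v$ with its axes meeting at $np_v$ and directed by the $\vec a_{ve}$. We set $x_e=0$.
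\item In the parallel case, the two trinoids have the same axes. We put the third axis on the line $p_vp_{v'}$, and reflect one trinoid in a plane orthogonal to it. We then translate each trinoid along this line so that its point $\vec b_3$ is at $np_v$ or $np_{v'}$. Here $x_e\perp\vec a$ is the offset of the axis of $e$ from the line.
\end{itemize}
In both cases, the end of the trinoid of $v$ along $e$ is asymptotic to $D(w_e\vec a_{ve},\vec b_{ve})$, where
\[
\vec b_{ve}=np_v+x_e+d_{ve}\,\vec a_{ve}
\]
and $d_{ve}$ is a continuous function of the weights.

Fix a small $\varepsilon_0>0$. Let $(n_e)$ be any integers with
\begin{equation}\label{eq:ne}
|n_e/n-\nu_e^0|\leq\varepsilon_0,
\end{equation}
and take $\nu_e=n_e/n$. For large $n$, Brouwer's theorem gives a solution $\delta=O(1/n)$ of the system $\delta_e=(d_{ve}+d_{v'e})/n$, $e=vv'$. Then (\ref{eq:len}) becomes
\[
\vec b_{v'e}=\vec b_{ve}+n_eT(w_e)\,\vec a_{ve}.
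\]
So the two ends along $e$ are graphs over the same Delaunay surface. We join them with a cutoff function in the middle of the tube $0\leq s\leq n_es_{w_e}$.

The result is a compact oriented surface $S_n$, which also depends on $(n_e)$. It consists of $2g-2$ pairs of pants of bounded size, which we call cores, and of $3g-3$ tubes. Hence it has genus $g$, uniformly bounded geometry and area $O(n)$. Its mean curvature is $1+O(e^{-\gamma n})$, with all derivatives.

\section{Perturbation of $S_n$}

\subsection{Mapping properties}

Let $\calK_n$ be the sum of the eigenspaces of $\calL=\calL_{S_n}$ with eigenvalues in $[-n^{-4},n^{-4}]$.

\begin{proposition}\label{pr:gap}
For $n$ large and all $(n_e)$ satisfying (\ref{eq:ne}), $\dim\calK_n=6$. Moreover, every $h\in\calK_n$ is within $O(e^{-\gamma n})\|h\|_{L^2}$ of a function $Y\cdot\vec N$, where $Y$ is a Killing field with $|Y|\leq c\|h\|_{L^2}$.
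\end{proposition}

\Proof The norm of $Y$ is measured with the origin in one of the cores. No nonzero Killing field is tangent to a trinoid, so $\|Y\cdot\vec N\|_{L^2}\geq c|Y|$. Also $\calL(Y\cdot\vec N)=O(e^{-\gamma n})|Y|$. So $\dim\calK_n\geq6$, and both assertions follow if we exclude $\dim\calK_n\geq7$. Assume that this inequality holds along a sequence. We may assume that the frameworks converge to a nondegenerate one, so that $n_e/n\to\nu_e=l_e/T(w_e)$, and that the trinoids converge after translation.

\Step{The limit problem.} By Proposition~\ref{pr:jac}, a bounded Jacobi field on the limit trinoid of $v$ is given by a translation $\dot p_v$ and, in the parallel case, a rotation rate $\varpi_v$. We put $\varpi_v=0$ in the transverse case. On the end $e$, this field is asymptotic to $\dot b_{ve}\cdot\vec N$, where $\dot b_{ve}=\dot p_v+\varpi_v\,\vec a\times x_e$. For a collection of such fields, one for each vertex, set
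\[
\dot F_{ve}=(\nu_e{\mathcal C}_e)^{-1}(\dot b_{v'e}-\dot b_{ve}),
\]
and consider the equations
\begin{equation}\label{eq:limit}
\sum_{e\ni v}\dot F_{ve}=0,\qquad\sum_{e\ni v}\dot F_{ve}\cdot(\vec a\times x_e)=0 .
\end{equation}
The second equation is present only in the parallel case.

In the transverse case, (\ref{eq:limit}) says that $\dot p\in\ker\calH$. In the parallel case there are $8$ unknowns. As $\sum w_e=0$ and $\sum w_ex_e=0$, the equations reduce to
\[
(\dot p_{v'}-\dot p_v)\cdot\vec a\ \sum_e\frac{T(w_e)}{T'(w_e)}=0,\qquad(\varpi_{v'}-\varpi_v)\sum_ew_e|x_e|^2=0,
\]
and both sums are positive. In either case the space of solutions has dimension $6$. Choose six points on the limit trinoids such that a solution which vanishes at these points is zero.

\Step{Passing to the limit.} There is $u_n\in\calK_n$ which vanishes at the corresponding six points of $S_n$ and has $\sup|u_n|=1$. Elliptic estimates show that $u_n$ is bounded in $C^2$ and that
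\[
\sup|\calL u_n|\leq c\,\big(\|\calL u_n\|_{L^2}+\|\calL^2u_n\|_{L^2}\big)\leq c\,n^{-7/2}.
\]
Along a subsequence, $u_n$ converges on each trinoid to a bounded Jacobi field. On each tube, Lemma~\ref{le:tube} gives a geometric Jacobi field $\phi_e$ with
\begin{equation}\label{eq:close}
\|(u_n-\phi_e)(s,\cdot)\|_{L^2(S^1)}\leq c\,(n^{-3/2}+e^{-\gamma d}).
\end{equation}
Seen from $v$, write $\phi_e=\phi[\dot f^n_{ve},\dot b^n_{ve}]$. By (\ref{eq:close}) near both ends of the tube, these parameters are bounded. By (\ref{eq:shift}),
\[
\dot b^n_{v'e}-\dot b^n_{ve}=n_e\,{\mathcal C}_e\,\dot f^n_{ve}.
\]
So $\dot f^n_{ve}=O(1/n)$. Then (\ref{eq:close}) shows that $\dot b^n_{ve}\to\dot b_{ve}$, the asymptotic data of the limit fields. Consequently $n\dot f^n_{ve}\to\dot F_{ve}$.

Now apply Green's formula to $u_n$ and $Y\cdot\vec N$, on the part of $S_n$ around $v$ bounded by the middle circles of the three tubes. We take for $Y$ a translation or, in the parallel case, the rotation about the line $p_vp_{v'}$. In both cases $Y$ is bounded on $S_n$, so the interior integral is $O(n^{-5/2})$. Up to $O(e^{-\gamma n})$, the boundary terms involve only the modes $0,\pm1$ of the Cauchy data of $u_n$, which are those of $\phi_e$. They are given by (\ref{eq:green}), where $\vec f\cdot dY(\dot b)=0$ for our fields $Y$. Multiplying by $n$ and passing to the limit, we get (\ref{eq:limit}).

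The limit fields vanish at the six points, so they are zero. Hence $\dot b^n_{ve}\to0$ and $n\dot f^n_{ve}\to0$, and $\phi_e\to0$ uniformly on each tube. By (\ref{eq:close}), the local convergence and elliptic estimates, $\sup|u_n|\to0$. This is a contradiction. \Qed

\subsection{The nonlinear argument}

The obstruction $\calK_n$ is removed by conservation of flux, in the spirit of \cite{Kap-2}.

\begin{proposition}\label{pr:nl}
For $n$ large and all $(n_e)$ satisfying (\ref{eq:ne}), there is a normal graph $\tilde S_n$ over $S_n$, of size $O(e^{-\gamma n})$, which has constant mean curvature. Its only Jacobi fields are the functions $Y\cdot\vec N$, where $Y$ is a Killing field.
\end{proposition}

\Proof Let $\Pi$ be the orthogonal projection on $\calK_n$, and let $H(\psi)$ be the mean curvature of the graph of $\psi$. On $\calK_n^\perp$, the inverse of $\calL$ has $L^2$ norm at most $n^4$. The geometry is bounded and the area is $O(n)$, so by Schauder estimates $\calL^{-1}(I-\Pi)$ has norm at most $c\,n^5$ from $C^{0,1/2}$ to $C^{2,1/2}$. The nonlinear part of $H$ satisfies uniform quadratic estimates, and $H(0)-1=O(e^{-\gamma n})$. The contraction principle gives $\psi=O(e^{-\gamma n})$ such that $h:=H(\psi)-1$ belongs to $\calK_n$.

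On any closed oriented immersed surface, $\int(H-1)\,Y\cdot\vec N=0$ for every Killing field $Y$. We apply this to the graph of $\psi$, with the field $Y$ associated with $h$ in Proposition~\ref{pr:gap}. We get $(1+O(e^{-\gamma n}))\|h\|^2_{L^2}=0$, so $h=0$.

By the min-max principle, the eigenvalues near $0$ of the Jacobi operators of $S_n$ and $\tilde S_n$ differ by $O(e^{-\gamma n})$. So the kernel on $\tilde S_n$ has dimension at most $6$, and the Killing fields fill it. \Qed

We can now state and prove the existence result.

\begin{theorem}\label{th:1}
Let $w\in(-3,0)\cup(0,1)$. Let $g\geq2$ if $w>-16/9$, and let $g$ be large enough, depending on $w$, otherwise. Then $D_w$ is the limit of a sequence of compact constant mean curvature surfaces of genus $g$, with uniformly bounded second fundamental forms, each of which has the following properties~:
\begin{itemize}
\item[(i)] Its only Jacobi fields come from Killing fields. In particular it is isolated, up to rigid motions, among constant mean curvature surfaces.
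\item[(ii)] It has no symmetry other than the identity.
\end{itemize}
Moreover, for each $g\geq2$ there is $c>0$ such that, for all large $R$, at least $c\,R^{3g-3}$ pairwise non congruent compact constant mean curvature surfaces of genus $g$ satisfy (i) and (ii) and have area at most $R$.
\end{theorem}

\Proof Take the framework of Lemma~\ref{le:frame}. Use the twisted trinoid at the vertex with distinct weights, and plain trinoids elsewhere. If $n_e/n\to\nu^0_e$, the weights converge to the initial ones. So the surfaces $\tilde S_n$, seen from the middle of the appropriate tube, converge to $D_w$. For $w\leq-16/9$ we let $\rho\to1$ and take a diagonal sequence; the curvature bound is uniform by Proposition~\ref{pr:tri}~(iii). Property (i) follows from Proposition~\ref{pr:nl}, and isolation from the implicit function theorem.

Delaunay surfaces have no umbilics, whereas every trinoid has some. So the umbilics of $\tilde S_n$ stay at bounded distance from the cores, and there are some near each core. It follows that a congruence between two of our surfaces maps cores to cores and tubes to tubes, up to pieces of bounded size.

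Assume that (ii) fails along a sequence, with symmetries $\Psi_n$ different from the identity. Near the twisted core, a subsequence converges to a congruence from the twisted trinoid to one of the trinoids. By Proposition~\ref{pr:tri}~(iv), this limit is the identity. So for large $n$, $\Psi_n$ is a holomorphic automorphism whose restriction to this core is homotopic to the inclusion. A lift of $\Psi_n$ to the hyperbolic plane then commutes with the fundamental group of the core, which is a non abelian Fuchsian group. Hence $\Psi_n$ is the identity, a contradiction. This proves (ii) for all large $n$ and all $(n_e)$ satisfying (\ref{eq:ne}).

For a given $n$, there are at least $c\,n^{3g-3}$ choices of $(n_e)$, and the areas are $O(n)$. If two choices give congruent surfaces, corresponding tubes have the same flux, so their weights differ by $O(e^{-\gamma n})$. Their lengths $n_eT(w_e)$ differ by $O(1)$. So the integers $n_e$ agree up to a permutation and a bounded error. Each congruence class therefore arises a bounded number of times, and the last assertion follows. \Qed

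\section{Tori}

We finally show that the bound $g\geq2$ cannot be lowered. No curvature bound is assumed here.

\begin{theorem}\label{th:2}
Let $w\in(-3,0)\cup(0,1)$. No sequence of compact constant mean curvature surfaces of genus $0$ or $1$ converges to $D_w$.
\end{theorem}

\Proof Assume that $S_n$ converges to $D_w$. For large $n$, the flux through the curve corresponding to a parallel is not zero, so this simple curve is not null homologous. Hence $S_n$ is a torus, and we can write
\[
S_n=\C/(2\pi i\,{\mathbb Z}+\varpi_n{\mathbb Z}),\qquad\re\varpi_n>0,
\]
where $2\pi i$ is the class of the curve. The Hopf differential is $Q_n\,d\zeta^2$ with $Q_n$ constant. The coordinate $\zeta$ is recovered by integrating its square root. So, for a suitable origin, $Q_n\to w/4$ and $\omega_n\to\omega$ smoothly on compact sets.

Let $M(\lambda)$ and $M'(\lambda)$ be the monodromies of $\alpha$ along $2\pi i$ and $\varpi_n$. They commute and are unitary on $S^1$. Because the immersion closes, they are $\pm I+O((\lambda-1)^2)$. From $M'$ we will build a harmonic function which vanishes to second order at $\lambda=1$, and show that this contradicts Hopf's boundary lemma.

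\Step{Step 1: the parameter $k$.} On $D_w$ we have $\tr M=2\cos\pi k$, with $k^2=1-wt$. The circle $|\lambda|=1$ corresponds to the segments $\pm J$, where $J$ joins $1$ to $\sqrt{1-w}$. On $\C\setminus\pm J$, $\lambda$ is an even holomorphic function of $k$ with values in the punctured disc. Below, $j$ is an integer with $|j|\geq2$. Fix $\rho>0$ so that the discs $|k-j|\leq6\rho$ are disjoint from each other and from $\pm J$. We claim that for large $n$~:
\begin{itemize}
\item[(a)] There is a real segment $J_n\to J$. On the complement $\calO$ of $\pm J_n$ and of the discs $|k-j|\leq\rho/2$, there is an even holomorphic function $\lambda(k)$, converging to that of $D_w$, such that $\tr M=2\cos\pi k$. It maps a neighborhood of $J_n$, with $J_n$ removed, conformally onto an inner collar of $S^1$.
\item[(b)] The point $\lambda(k)$, for $\rho/2<|k-j|\leq4\rho$, lies in a disc with a holomorphic coordinate $v$, $|v|\leq5\rho$, on which $\tr M=2(-1)^j\cos\pi\sqrt{v^2+\delta_j^2}$. Here $\delta_j\in\C$ and, for every $p$, $\sum|j|^p|\delta_j|^2\to0$ as $n\to\infty$.
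\end{itemize}
To see this, use the form (\ref{eq:kappa}) of $\alpha$, in which $\varphi$ has the constant eigenvalues $\pm\frac12\sqrt{Q_n}$. Along the circle $s=0$, the usual recursive diagonalization gives, for every $N$, a periodic gauge in which $\alpha$ is diagonal up to $O(\kappa^N)$. Hence, as $\kappa\to0$ and uniformly in $n$,
\[
\tr M=2\cos\pi k_N+O\big(|\kappa|^Ne^{\pi|\im k_N|}\big).
\]
Here $k_N=\sqrt{Q_n}\,\kappa^{-1}+O(1)$ is a Laurent polynomial in $\kappa$, whose coefficients converge as $n\to\infty$.

For large $|k|$, Rouch\'e's theorem gives (a). For large $|j|$, write $\tr M=2(-1)^j\cos\pi u$ near $k_N=j$. Then $u^2=(k_N-j)^2+O(|j|^{-N})$. So $u^2$ has a single critical point, with critical value $\delta_j^2=O(|j|^{-N})$, and we take $v^2=u^2-\delta_j^2$.

For bounded $k$ away from $\pm J$, we argue in the same way, using the locally uniform convergence of $\tr M$. Its limit has no critical points in the open disc other than $k=j$, and we get $\delta_j\to0$ for each $j$.

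Near $S^1$, the function $2+\tr M=\det(M+I)$ vanishes to order at least $4$ at $\lambda=1$. Its limit vanishes there to order $4$, and nowhere else near $S^1$. So $2\cos(\pi k/2)=\sqrt{2+\tr M}$ defines a holomorphic function $k(\lambda)$ near $S^1$, which is real on $S^1$ and converges to $\sqrt{1-wt}$. We set $J_n=k(S^1)$, and the argument principle completes the proof of (a).

\Step{Step 2: a harmonic function.} For $k\in\calO\setminus\{0\}$, the eigenvalue $e^{i\pi k}$ of $M$ is simple. Let $\mu(k)$ be the eigenvalue of $M'$ on the same eigenline. It extends holomorphically across $0$, and $\mu(-k)=1/\mu(k)$. For fixed $n$, the same diagonalization along the second generator gives $\log|\mu|=\frac12\re(\varpi_nk)+O(1)$ at infinity (compare \cite{Hit}). Let $h$ be a positive multiple of $\log|\mu|+\frac12\im\varpi_n\,\im k$. Then $h$ is harmonic and odd, and it vanishes on $\pm J_n$. At infinity, $h=c_n\re k+O(1)$ with $c_n>0$. As a function of $\lambda$ on the collar,
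\begin{equation}\label{eq:flat}
h=O(|\lambda-1|^2).
\end{equation}

Let $\|h\|_j$ be the supremum of $|h|$ on $2\rho\leq|k-j|\leq4\rho$, and put $u=k-j$. Assume first that $\delta_j\neq0$. By (b), $h$ extends harmonically to the curve $u^2=v^2+\delta_j^2$, and it is odd under $u\mapsto-u$. This curve is an annulus with coordinate $\xi=(u+v)/2$, in which the involution is $\xi\mapsto-\delta_j^2/4\xi$. We choose the sign of $v$ so that $\xi=u+O(|\delta_j|^2)$ on our sheet, for $|u|\geq\rho$. On $|\delta_j|^2/12\rho\leq|\xi|\leq3\rho$ we have $|h|\leq\|h\|_j$ by the maximum principle, and the Laurent expansion of $h$ reads
\[
h=a_j\log\frac{2|\xi|}{|\delta_j|}+\re\big(g_j(\xi)-g_j(-\delta_j^2/4\xi)\big),
\]
with $g_j$ holomorphic in $|\xi|<3\rho$ and $g_j(0)=0$. Hence, on $\rho\leq|u|\leq2\rho$,
\[
h=a_j\log\frac{2|u|}{|\delta_j|}+\re g_j(u)+O\big(|\delta_j|^2\|h\|_j\big).
\]

For any function $\psi$, let $\psi_j$ be the harmonic function in $|k-j|\leq2\rho$ with the same boundary values. On the circle $|k-j|=\rho$, define
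\[
{\mathcal D}_j\psi=\psi-\psi_j+\vartheta_j\,\psi_j(j),\qquad\vartheta_j=\frac{\log2}{\log(4\rho/|\delta_j|)}\in[0,1/4].
\]
The expansion gives
\begin{equation}\label{eq:Dj}
|{\mathcal D}_jh|\leq c\,|\delta_j|^2\|h\|_j .
\end{equation}
This also holds if $\delta_j=0$, with $\vartheta_j=0$, since $h$ then extends harmonically to the disc.

\Step{Step 3: positivity.} We normalize $h$ by $\sup_j|j|^{-p}\|h\|_j=1$, where $p\geq1$ depends only on $\rho$ and is fixed in Step 4. Let $h^\pm(k)=h(k)\pm h(\bar k)$. By (\ref{eq:Dj}) and (b), $|{\mathcal D}_jh^\pm|\leq e_j$, where $\sum e_j\log|j|\to0$. We work on the set $\calO'\subset\calO$ where $|k-j|\geq\rho$ for all $j$.

The function $h^-$ is bounded and vanishes on the real axis. Since $h^-_j(j)=0$, the Schwarz lemma for harmonic functions gives $|h^-_j|\leq\frac35\sup|h^-|$ on $|k-j|=\rho$. The maximum principle in the upper half of $\calO'$ gives $\sup|h^-|\leq\frac35\sup|h^-|+\sup e_j$. So $h^-\to0$ uniformly.

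The function $h^+$ vanishes on the imaginary axis and on $J_n$, and it is bounded below for $\re k\geq0$. On this half of $\calO'$, and for $\varepsilon>0$, consider
\[
\psi=h^++\sum_{j\geq2}\frac{e_j}{\log2}\,\log\Big|\frac{k+j}{k-j}\Big|+\varepsilon\re\sqrt k .
\]
Each added term is nonnegative and has ${\mathcal D}_j\geq0$, and the $j$-th term of the sum has ${\mathcal D}_j\geq e_j$. So ${\mathcal D}_j\psi\geq0$ for all $j\geq2$. Also $\psi\to+\infty$ at infinity.

If $\psi$ had a negative minimum $m$, it would be attained on a circle $|k-j|=\rho$. At that point, Harnack's inequality for $\psi_j-m$ would give
\[
m\geq\psi_j-\vartheta_j\psi_j(j)\geq m+\big(\tfrac13-\vartheta_j\big)\big(\psi_j(j)-m\big)-\vartheta_jm>m,
\]
because $\psi_j(j)>m$ by the strong maximum principle. Hence $\psi\geq0$. The sum in $\psi$ is bounded by $c\sum e_j\log j$. Letting $\varepsilon\to0$, we obtain $h^+\geq-o(1)$ on the right half of $\calO'$.

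\Step{Step 4: conclusion.} Let $k_*=2+3\rho$. Every point of $2\rho\leq|k-j|\leq4\rho$, $j\geq2$, is joined to $k_*$ by a Harnack chain of length $O(\log j)$ in the right half of $\calO'$. Since $2h=h^++h^-$, Step 3 gives
\[
\|h\|_j\leq c\,j^p\,\big(h^+(k_*)+o(1)\big)
\]
for some $p\geq1$ depending only on $\rho$. This is our choice of $p$. By the normalization, $h^+(k_*)$ stays between two positive constants.

By Harnack's inequality and the maximum principle, a subsequence of the functions $h$ converges on an inner collar of $S^1$. The limit is a positive harmonic function which vanishes on $S^1$. By Hopf's lemma, its gradient at $\lambda=1$ is not zero. By reflection, the convergence is $C^1$ up to $S^1$. This contradicts (\ref{eq:flat}). \Qed

\end{document}
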